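\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\cat}{\mathrm{CAT}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Proper cubical actions for Artin groups of extra-large type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Artin group whose labels are all at least $4$ acts metrically properly on a finite-dimensional $\cat(0)$ cube complex. In particular, such a group has the Haagerup property and is weakly amenable. The complex is the product of a square complex, obtained by collapsing the Garside elements of the dihedral subgroups, and of a complex recording linking numbers. Properness rests on an exact control of convex subcomplexes of the modified Deligne complex. As a complement, we show that the image of the Burau representation of the four-strand braid group has the Haagerup property.
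\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph with vertex set $S$, in which each edge $e=\{s,t\}$ carries an integer label $m_e\geq 2$. The corresponding \emph{Artin group} is
$$A=\langle S\mid \underbrace{sts\cdots}_{m_e}=\underbrace{tst\cdots}_{m_e}\ \text{ for each edge } e=\{s,t\}\rangle .$$
Its quotient by the squares of the generators is a Coxeter group $W$. Following Appel and Schupp \cite{AS}, we say that $A$ is of \emph{extra-large type} if all labels are at least $4$.

An isometric action of a group $G$ is \emph{metrically proper} if for some point $x$ and every $r$, only finitely many $g\in G$ satisfy $d(x,gx)\leq r$. A group with such an action on a Hilbert space has the \emph{Haagerup property} \cite{CCJJV}. Coxeter groups act properly on finite-dimensional $\cat(0)$ cube complexes \cite{NR}, and therefore have this property. Whether Artin groups act properly on $\cat(0)$ cube complexes, or at least have the Haagerup property, is an open problem, see \cite{Ha2}.

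The answer is positive for right-angled Artin groups, which are cocompactly cubulated. Cocompact cubulations are rare, however \cite{HJP,Ha1}. For example, an Artin group of extra-large type whose graph contains a triangle has none, even virtually. The closest earlier work is due to Haettel \cite{Ha2}, who constructed proper, non-cocompact cubical actions for several classes of triangle-free graphs. We know of no published result giving the Haagerup property for a single Artin group of extra-large type whose graph contains a triangle.

\head{Statement of results.} We solve the problem for extra-large type, with no condition on the shape of the graph.

\begin{theoremalph}\label{A}
Every Artin group of extra-large type acts metrically properly on a finite-dimensional $\cat(0)$ cube complex.
\end{theoremalph}

A group with such an action has the Haagerup property \cite{CCJJV}, and it is weakly amenable with Cowling--Haagerup constant $1$ \cite{GH,Mi}. Together with \cite{HK,Tu}, this gives the following.

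\begin{coralph}
Every Artin group of extra-large type has the Haagerup property and is weakly amenable with constant $1$. It is $K$-amenable and satisfies the Baum--Connes conjecture with coefficients.
\end{coralph}

\head{Smaller labels.} Our construction does not apply to the labels $2$ and $3$. A basic test case there is the braid group $B_4$, for which a different and short argument gives a partial answer.

\begin{theoremalph}\label{C}
The image of the reduced Burau representation of $B_4$ has the Haagerup property.
\end{theoremalph}

Thus $B_4$ has the Haagerup property if this representation is faithful. A proof of faithfulness has been announced by Bharathram, Birman and Brendle. We have not verified it, and we make no claim about $B_4$ itself.

\head{Strategy of the proof.} We follow the approach of Martin and Przytycki \cite{MP} to the modified Deligne complex $\Phi$. They enlarge the angles at the dihedral vertices and neutralise the standard trees, which carry the large stabilisers. They then exploit the fact that, in a negatively curved complex with finitely many shapes, coarse closeness forces two convex sets to share cells. They obtain acylindricity in this way. We use the same three steps to show that certain walls cannot cancel.

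Let $D<A$ be generated by the Garside elements of the dihedral subgroups. Collapsing the cosets of $D$ crushes the standard trees to lines, and turns the Cayley complex into a $\cat(0)$ square complex $Y$. This complex is a relative of those used in \cite{BM,Ja}. To detect $D$, we use linking numbers with the lifts of the walls of $W$, which we call mirrors. An element with small displacement in $Y$ is a product of a few generators and of powers of Garside elements. We show that almost each of these powers is linked with a mirror that meets none of the others. The few remaining powers are treated by an extremal argument in a systolic complex.

\head{Organisation of the article.} Section~\ref{s2} describes closed paths in dihedral Artin groups. In Section~\ref{s3} we construct convex subcomplexes of $\Phi$, and in Section~\ref{s4} the two cube complexes. Theorem~\ref{A} is proved in Section~\ref{s5}, and Theorem~\ref{C} in Section~\ref{s6}, which is independent of the rest.

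\section{Preliminaries on dihedral Artin groups}\label{s2}

Let $A_e$ be the Artin group of one edge $e=\{s,t\}$ with label $m\geq4$. Its \emph{Garside element} $\Delta=\Delta_e$ is the common value of the two sides of the relation. Conjugation by $\Delta$ permutes $\{s,t\}$.

Let $L$ be the graph with edge set $A_e$ in which $g$ joins the vertices $g\langle s\rangle$ and $g\langle t\rangle$. A path passing from the edge $g$ to the edge $gx^a$, where $x\in\{s,t\}$, has \emph{turn} $a$ at the vertex $g\langle x\rangle$. The homomorphism $A_e\to\Z$ sending $s,t$ to $1$ shows that the turns of a closed path have sum zero.

Let $\T$ be the graph formed by the sides and ideal vertices of the regular tessellation of the hyperbolic plane by ideal $m$-gons. The \emph{turn} of a path in $\T$ at a vertex is the number of anticlockwise steps from the incoming edge to the outgoing one.

\begin{lem}\label{cover}
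There is a covering map $p\colon L\to\T$ that preserves turns and sends the edges $g$ and $g\Delta$ to the same edge.
\end{lem}

\begin{proof}
Consider the edges of $\T$ with endpoints labelled $s$ and $t$. Let each generator act on the right, rotating such an edge by one step about the endpoint with that label. Both sides of the relation carry an edge once around a polygon. They return it to itself, with the labels exchanged exactly when $m$ is odd. Hence $A_e$ acts, and $p$ is an orbit map.
\end{proof}

The polygons of $\T$ are glued in the pattern of a tree. This has two consequences.
\begin{itemize}
\item[(T1)] A simple cycle in $\T$ has length at least $m$. Its turns have the same sign, and at least four of them are $\pm1$.
\item[(T2)] A reduced path of length at most $2$ between vertices of a polygon lies in that polygon.
\end{itemize}
For (T1), the cycle bounds a union of polygons with no interior vertex. This is either one polygon, or it has two extremal polygons, each contributing $m-2$ turns $\pm1$. For (T2), a path that leaves the polygon needs at least $m-1$ edges to return.

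A \emph{loop} is a path in $L$ that $p$ maps once around a simple cycle. Its \emph{inner} turns are those at vertices other than its ends. By (T1) they have the same sign, and at least three of them are $\pm1$. Any non-trivial reduced path whose ends have the same image in $\T$ contains a loop.

\begin{lem}\label{closed}
A non-trivial cyclically reduced closed path $\gamma$ in $L$ has length at least $2m$. Its cyclic sequence of turns cannot consist of
\begin{itemize}
\item[(a)] a run of even turns and at most six other turns, or
\item[(b)] a run of turns alternating between $+1$ and $-1$, and at most five other turns.
\end{itemize}
\end{lem}

The first assertion is \cite[Lem~6]{AS}.

\begin{proof}
The path $\gamma$ contains a loop. This loop is not all of $\gamma$, since the turns of $\gamma$ have sum zero. The complementary subpath also has ends with the same image, and so contains a second loop. Thus $\gamma$ has length at least $2m$.

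In case (a), the other turns are consecutive and include three inner turns of each loop. They therefore also include the turn at an end of a loop, so there are at least seven of them.

In case (b), number the vertices cyclically so that the run consists of all vertices except $1,\ldots,5$. It has at least three vertices. The inner vertices of a loop cannot include two consecutive vertices of the run, so they lie in $\{0,\ldots,6\}$. The two sets of inner vertices are then $\{0,1,2\}$ and $\{4,5,6\}$. Hence both loops go around squares, and the vertices $-1,3,7$ have the same image $c$. The subpath from $7$ to $-1$ has alternating turns, so it contains no loop and is trivial. Thus $\gamma$ has length $8$, and the turns at $6$ and $0$ agree. All six inner turns are then equal, say to $+1$. The first edge of each loop is one step after its last edge around $c$, so the turns at $3$ and $7$ have sum $2$. The sum of all turns is $8$, a contradiction.
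\end{proof}

\section{Convex subcomplexes of the modified Deligne complex}\label{s3}

Until the end of Section~\ref{s5}, the group $A$ is of extra-large type, and $M$ is its largest label. By \cite{vdL}, the Artin groups $A_T$ of the induced subgraphs on subsets $T\subseteq S$ embed in $A$, and $A_T\cap A_{T'}=A_{T\cap T'}$. After adding a generator joined to all others with label $4$, we may thus assume that $\Gamma$ has no isolated vertex.

We call the elements of $A$ \emph{chambers}, the cosets $g\langle s\rangle$ \emph{panels}, and the cosets $gA_e$ \emph{residues}. Two distinct residues intersect in a panel, in a chamber, or not at all. The panels and chambers of a residue $v$ form a copy $L_v$ of the graph $L$.

\subsection{The metric}
Let $K$ be the cone over the barycentric subdivision of $\Gamma$. Its vertices have types $\emptyset$, $\{s\}$ and $e$. The \emph{modified Deligne complex} $\Phi$ \cite{CD} is the simply connected complex obtained from the copies $gK$, for $g\in A$, by gluing the chambers of each panel $g\langle s\rangle$ along the star of $s$ in the subdivided $\Gamma$. Its vertices of type $e$ are the residues.

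Give each triangle the Euclidean metric with angles $\frac\pi3,\frac\pi2,\frac\pi6$ at the vertices of types $\emptyset,\{s\},e$. The corresponding links are $\Gamma$ with edges of length $\frac{2\pi}3$, a complete bipartite graph with edges of length $\frac\pi2$, and $L_v$ with edges of length $\frac\pi3$. By Lemma~\ref{closed}, $\Phi$ is $\cat(0)$. It is also $\delta$-hyperbolic for some $\delta$, being bi-Lipschitz equivalent to the $\cat(-1)$ complex of \cite[\S3.1]{MP}.

The next lemma is our version of the passage from coarse to exact closeness in \cite[\S5.2]{MP}.

\begin{lem}\label{three}
There is $\kappa$ such that any pairwise intersecting convex subcomplexes $B_1,B_2,B_3$ of $\Phi$ satisfy $d(B_1\cap B_2,B_1\cap B_3)\leq\kappa$.
\end{lem}

\begin{proof}
Barycentric coordinates are uniformly Lipschitz, and every point has a coordinate at least $\frac13$. So there is $\epsilon>0$ such that the minimal simplices containing two $\epsilon$-close points share a vertex. Let $\rho$ be the diameter of a triangle. A point of $B_1$ that is $\epsilon$-close to $B_2$ is then within $\rho$ of $B_1\cap B_2$.

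Let $x\in B_1$, let $q$ be its projection to $B_1\cap B_2$, and suppose $d(q,x)\geq2\rho$. The convex function $d(\cdot,B_2)$ on $[q,x]$ vanishes at $q$ and is at least $\epsilon$ at distance $2\rho$ from $q$. Hence $d(x,B_2)\geq\epsilon\, d(q,x)/2\rho$. The same holds for $B_3$.

Now take a geodesic triangle with vertices in the three pairwise intersections. Its side in $B_1$ has a point within $\delta$ of both other sides. This point is uniformly close to $B_1\cap B_2$ and to $B_1\cap B_3$.
\end{proof}

We will use the following criterion. Let $N$ be a connected complex made of copies of $K$, glued along panels or at residue vertices. Let $N\to\Phi$ send each copy isomorphically to a chamber, and the copies sharing a panel to distinct chambers. Suppose that each link $\Lambda\to L_u$ at a residue vertex satisfies:
\begin{itemize}
\item[$(*)$] every reduced path of length $0$, $1$ or $2$ between the images of two vertices of $\Lambda$ lifts to a path between these vertices.
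\end{itemize}
Then all link maps preserve distances truncated at $\pi$; at the other points this is automatic. So the map is a local isometric embedding. By \cite[Prop~II.4.14]{BH}, it is an embedding with convex image.

\subsection{Garside elements and standard trees}
Let $D<A$ be the subgroup generated by all the $\Delta_e$. For a coset $y=gD$, let $yK$ be the union of its chambers. Let $T_y$ be the bipartite incidence graph of the chambers of $y$ and the residues meeting $y$.

\begin{prop}\label{D}
The group $D$ is free on the $\Delta_e$. The subcomplex $yK$ is convex, and its chambers meet only at residue vertices. The graph $T_y$ is a tree, in which the neighbours of $gA_e$, for $g\in y$, are the $g\Delta_e^j$.
\end{prop}

\begin{proof}
Take a copy of $K$ for each element of the free group on the $\Delta_e$, and glue the copies in each coset of $\langle\Delta_e\rangle$ at their vertex of type $e$. A link at such a vertex is the disjoint union of the edges $g\Delta^j$. These edges have the same image in $\T$, and they are distinct since $\Delta$ has infinite order. As $p$ is a covering, they are disjoint in $L$. A reduced path of length at most $2$ between their endpoints projects into their common image, because $\T$ has girth at least $4$. This gives $(*)$.
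\end{proof}

Label a chamber $g\in y$ by a generator $s$. For each edge $e\ni s$, add the residue $gA_e$ and label each $g\Delta_e^j$ by $\Delta_e^{-j}s\Delta_e^j$. Repeat this from the new chambers. Since $T_y$ is a tree, we obtain a subtree with one label on each chamber, which we call a \emph{standard subtree}. A chamber and its label determine a \emph{labelled panel}. All labelled panels are fixed by $gsg^{-1}$, so they lie on one standard tree in the sense of \cite{MP}.

Each residue of $T_y$ lies in exactly two standard subtrees. \emph{Distinct standard subtrees share at most one residue.} Indeed, otherwise they share a chamber together with two residues containing it. The types of these residues have only one generator in common, which must be the label in both subtrees.

\subsection{Carriers}

\begin{defin}\label{adm}
Let $\Theta$ be a bipartite tree, with a map sending one class of vertices to panels, the other to residues, and edges to inclusions. The images of the neighbours of a residue vertex $\theta$ are \emph{active} at $\theta$. We call $\Theta$ \emph{admissible} if it satisfies (1), (2), and one of (3) and (3$'$).
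\begin{itemize}
\item[(1)] The neighbours of a panel vertex map bijectively to the residues containing that panel.
\item[(2)] The neighbours of $\theta$ map to panels at pairwise distance at least $2$ in $L_\theta$.
\item[(3)] (\emph{Even case.}) A path of length $2$ between panels active at $\theta$ has even turn.
\item[(3$'$)] (\emph{Alternating case.}) Each panel vertex has a marked edge $g\to gs$ of the Cayley graph in its panel. Up to reversal, a path of length $2$ between panels active at $\theta$ has turn $+1$, and consists of the head of the first marked edge followed by the tail of the second.
\end{itemize}
The \emph{carrier} $N(\Theta)\subseteq\Phi$ is the union of the chambers in the residues of $\Theta$.
\end{defin}

\begin{prop}\label{carrier}
An admissible tree maps injectively, and its carrier is convex. A chamber lies in at most one panel of $\Theta$. If it lies in two residues of $\Theta$, then they intersect in that panel.
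\end{prop}

\begin{proof}
For each residue vertex $\theta$, take copies of the chambers of its residue, glued along the panels of that residue. Identify the copies of $g$ belonging to $\theta$ and $\theta'$ whenever these have a common neighbour whose panel contains $g$. By (2), a chamber of the resulting complex $N$ belongs either to one $\theta$, or to all the neighbours of one panel vertex. It suffices to verify $(*)$.

Call a panel of $N$ \emph{full} if it belongs to some $\theta$. Any other panel lies in just one chamber. Let $\Lambda$ be the link at a vertex over a residue $u$ of type $\{t,r\}$. If a chamber of $\Lambda$ belongs to some $\theta$ of that type, then $\Lambda=L_u$. Assume otherwise.

Call an edge of $\Lambda$ a \emph{core edge} if both its endpoints are full. A core edge is a chamber in an active panel of some type $s\notin\{t,r\}$. Its endpoints belong to residue vertices of types $\{s,t\}$ and $\{s,r\}$. Hence the turn between two core edges is the turn of a path as in (3) or (3$'$). In the alternating case, a turn $+1$ arrives at a tail, so the next such turn is $-1$, and vice versa.

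In a reduced path of $\Lambda$, all edges except possibly the first and last are core edges. Thus all its turns except possibly the first and last are even, or alternate between $+1$ and $-1$. If $(*)$ failed, such a path and at most two more edges would form a non-trivial cyclically reduced closed path in $L_u$. All but at most five consecutive turns of it would be even, or would alternate. This contradicts Lemma~\ref{closed}.
\end{proof}

\begin{lem}\label{meet}
Let $\Theta$ be admissible and let $U$ be a subtree of $T_y$. Assume one of the following.
\begin{itemize}
\item[(a)] $\Theta$ is even, and $U$ consists of a residue of $\Theta$ and its neighbours in $T_y$, none of which lies in a panel of $\Theta$.
\item[(b)] $\Theta$ is alternating, and $U$ is a standard subtree whose labelled panels belong to $\Theta$.
\end{itemize}
Then $N(\Theta)\cap yK$ is the union of the chambers of $U$.
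\end{lem}

\begin{proof}
The intersection is convex and contains these chambers. Suppose it is larger. Then there are a chamber $g\in U$, a residue $u=gA_e\notin U$, and $j\neq0$, such that the link $\Lambda$ of $N(\Theta)$ at $u$ contains an endpoint of $g\Delta_e^j$.

If $u$ were in $\Theta$, then $g$ would lie in a panel of $\Theta$ contained in $u$, by Proposition~\ref{carrier}. This is excluded in (a), and it forces $u\in U$ in (b). So $\Lambda$ is a connected graph as in the preceding proof. It contains a reduced path from an endpoint of $g$ to another vertex with the same image in $\T$. This path contains a loop.

In (a) this is impossible, since the path has at most two odd turns. In (b), let $s$ be the label of $g$. If both generators in $e$ are adjacent to $s$ in $\Gamma$, then both endpoints of $g$ are full. All turns of the path except the last then alternate, so no three consecutive turns have the same sign. If some generator in $e$ is not adjacent to $s$, then $\Lambda$ is an edge or the star of a vertex, and contains no loop.
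\end{proof}

\section{Two cube complexes}\label{s4}

\subsection{The square complex $Y$}
Write $(g,s)$ for the edge $g\to gs$ of the Cayley graph. An \emph{alternating line} is a bi-infinite directed path labelled $\cdots stst\cdots$, where $e=\{s,t\}$ is an edge of $\Gamma$. Form the quotient of the Cayley graph by the identifications
$$g\sim g\Delta_e,\qquad (g,s)\sim(g\Delta_e,\Delta_e^{-1}s\Delta_e)\ \text{ for }s\in e.$$
Its vertices are the cosets of $D$, and each alternating line maps to a path of period $m_e$. For each alternating line, attach an $m_e$-gon along one period. Subdivide each polygon into squares by joining its centre to the midpoints of its sides. We obtain a square complex $Y$ with an action of $A$. Let $o$ be the vertex $D$, and let $d_Y$ be the edge-path metric of the subdivided complex.

\begin{prop}
The square complex $Y$ is $\cat(0)$.
\end{prop}

\begin{proof}
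A closed path in the unsubdivided $1$-skeleton lifts to a closed path in the Cayley graph with jumps by elements of $D$. Each jump by $\Delta_e^{\pm1}$ can be realised by a path mapping to the boundary of a polygon. Each defining relator maps to the boundaries of two polygons. Hence $Y$ is simply connected.

The link at the centre of a polygon is a cycle of length at least $4$. The link at a midpoint is complete bipartite. The link at a coset $y$ has two vertices $U^+,U^-$ for each standard subtree $U\subseteq T_y$, given by the outgoing and incoming edges with the labels of $U$. Each residue of $T_y$ lies in two standard subtrees $U\neq U'$, and contributes the two link edges $U^+U'^-$ and $U'^+U^-$. So this link is bipartite. It has no double edge, since $U$ and $U'$ share at most one residue. All links thus have girth at least $4$.
\end{proof}

By a \emph{letter} we mean an element of $S^{\pm1}$.

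\begin{lem}\label{words}
Let $d_Y(o,go)\leq r$. Then $g$ is a product of at most $Mr$ letters and some elements of $D$. If moreover $g\in A_e$, then $g$ is a power of $\Delta_e$ followed by at most $Mr$ letters.
\end{lem}

\begin{proof}
For the first assertion, push a path off the centres of the polygons and lift it. For the second, let $P$ be the complex constructed in the same way from $A_e$ alone. The map $P\to Y$ sends each link injectively onto an induced subgraph: at a coset the image consists of $U^+U'^-$ and $U'^+U^-$, and at a midpoint it is a path of length $2$ through both half-edges. So $P$ embeds as a convex subcomplex, and we apply the first assertion in $P$.
\end{proof}

\begin{lem}\label{hyperplane}
For each hyperplane $H$ of $Y$ there is an alternating admissible tree $\Theta_H$ whose marked edges are the Cayley edges with a half dual to $H$.
\end{lem}

\begin{proof}
Inside a polygon, a segment of $H$ joins the terminal half of a side $i-1$ to the initial half of the side $i+1$. Form a graph whose panel vertices are the halves of Cayley edges dual to $H$, and whose residue vertices are these segments. Join a half-edge to a segment if it lies on the alternating line of that polygon and maps to an end of the segment. This graph is connected. Let $\Theta_H$ be its universal cover.

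A Cayley edge lies on one alternating line in each residue containing it, which gives (1). An alternating line in a residue $v$ is a path in $L_v$ with all turns $+1$. It is therefore embedded and winds around one polygon of $\T$. The active panels lie over two non-adjacent vertices of that polygon. By (T2), every reduced path of length at most $2$ between them runs along the line. This gives (2) and (3$'$).
\end{proof}

\subsection{Mirrors and the complex $Z$}
The \emph{reflection} of a panel $g\langle s\rangle$ is the image of $gsg^{-1}$ in $W$. In a residue of type $e$, the following facts come from the dihedral group of order $2m_e$.
\begin{itemize}
\item[(R1)] Exactly $m_e$ reflections occur. Each occurs once along each side of the defining relation.
\item[(R2)] Adjacent panels have different reflections. The neighbours of a panel have two reflections in all, and two neighbours have the same one exactly when the turn between them is even.
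\item[(R3)] The panels of $g$ and those of $g\Delta_e$ have the same pair of reflections.
\end{itemize}

Fix a reflection, and consider the incidence graph of the panels with that reflection and the residues containing them. A connected component of this graph is a \emph{mirror}. Exactly $m_e$ mirrors pass through a residue of type $e$. By (R2), the universal cover of a mirror is an even admissible tree. Thus a mirror is itself such a tree, by Proposition~\ref{carrier}.

For a mirror $\Omega$, let $f_\Omega(g)$ be the signed number of edges lying in panels of $\Omega$ along a Cayley path from $1$ to $g$. By (R1) it does not depend on the path. Set
$$b(g)=\sum_\Omega f_\Omega(g)\,\Omega,\qquad \beta_v=\sum_{\Omega\ni v}\Omega .$$
A letter changes $b$ by $\pm\Omega$ for one mirror $\Omega$, and $b(g\Delta_e^j)=b(g)+j\beta_{gA_e}$. We write $\|\cdot\|$ for the $\ell^1$-norm.

\begin{prop}\label{Z}
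The group $A$ acts on a finite-dimensional $\cat(0)$ cube complex $Z$ with a vertex $z$ such that $d_Z(z,gz)=\|b(g)\|$.
\end{prop}

\begin{proof}
The partitions $\{f_\Omega\leq k\}\sqcup\{f_\Omega>k\}$ of $A$, for $k\in\Z$, form an invariant wall structure. Exactly $\|b(g)\|$ walls separate $1$ from $g$. Let $Z$ be the dual cube complex \cite{CN}. We must bound the size of a family of pairwise crossing walls.

Walls of the same mirror are nested. Suppose that $\Omega,\Omega'$ have no common residue. Then $f_\Omega$ has a constant value $c$ on the chambers of $N(\Omega')$, and $f_{\Omega'}$ has a constant value $c'$ on those of $N(\Omega)$. Following a Cayley path from $g$ until it first meets one of the two carriers, we see that $f_\Omega(g)=c$ or $f_{\Omega'}(g)=c'$. So walls of $\Omega$ and $\Omega'$ do not cross.

Pairwise crossing walls therefore give distinct reflections of $W$, any two of which generate a finite group. Such families have bounded size \cite[Lem~3]{NR}.
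\end{proof}

\section{Properness of the action}\label{s5}

We show that the action of $A$ on $Y\times Z$ is metrically proper. We need the following proposition, which is proved in Section~\ref{s52}.

\begin{prop}\label{free}
Every non-empty finite set $V$ of residues has an element $v$ such that some mirror through $v$ contains no other element of $V$.
\end{prop}

\subsection{Mirrors between two cosets}
A mirror $\Omega$ through a residue $v\in T_y$ is \emph{transverse to $y$ at $v$} if no chamber of $v\cap y$ lies in a panel of $\Omega$. By (R3), this excludes exactly two mirrors through $v$. By Lemma~\ref{meet}(a), a mirror transverse to $y$ at $v$ contains no other residue of $T_y$.

\begin{lem}\label{gate}
There is $\kappa'$ with the following property. Suppose that a geodesic in $(Y,d_Y)$ from a coset $y$ to a coset $y'$ starts with a half-edge $U^\pm$. If a mirror $\Omega$ is transverse to $y$ at $v$ and contains a residue of $T_{y'}$, then $v$ is within $\kappa'$ of $U$ in $T_y$.
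\end{lem}

\begin{proof}
The hyperplane $H$ dual to $U^\pm$ separates $y$ from $y'$. There is a Cayley path from $y$ to $y'$ all of whose chambers lie in $N(\Omega)$. Its image in $Y$ crosses $H$, so $N(\Omega)$ meets $N(\Theta_H)$. Apply Lemma~\ref{three} to $yK$, $N(\Omega)$ and $N(\Theta_H)$. By Lemma~\ref{meet}, the chambers of $v\cap y$ come within $\kappa$ of those of $U$. A geodesic between them lies in $yK$ and passes through every residue separating them in $T_y$. This bounds the distance in $T_y$.
\end{proof}

Let $v$ be a residue of a standard subtree $U$, and let $\tau\subset v$ be a labelled panel of $U$. Call a mirror through $v$ \emph{remote from $U$} if its reflection is not that of $\tau$ or of a neighbour of $\tau$ in $L_v$. By (R2) this excludes three mirrors. Since all labels are at least $4$, a remote mirror exists.

\begin{lem}\label{two}
There is $c$ with the following property. Let $y\neq y'$ be cosets and let $\sigma$ be an embedded path in $T_y$. Then there is a standard subtree $U\subseteq T_y$ such that all but at most $c$ residues $v$ of $\sigma$ satisfy the following.
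\begin{itemize}
\item If $v\notin U$, then no mirror transverse to $y$ at $v$ contains a residue of $T_{y'}$.
\item If $v\in U$, then no mirror through $v$ remote from $U$ contains a residue of $T_{y'}$ other than $v$.
\end{itemize}
\end{lem}

\begin{proof}
Take $U$ as in Lemma~\ref{gate}. Boundedly many vertices of $\sigma$ lie within $\kappa'$ of $U$ but outside $U$. This gives the first item.

Let $g\in U$ have label $s$, and set $y_k=gs^kD$. Multiplying each chamber of $U$ on the right by the $k$-th power of its label identifies $U$ with a standard subtree $U_k\subseteq T_{y_k}$ having the same residues. A mirror through $v\in U$ remote from $U$ is transverse at $v$ to every $y_k$. Choose $k$ minimising $d_Y(y_k,y')$. If $y_k=y'$, the second item follows from Lemma~\ref{meet}(a).

Otherwise, some geodesic from $y_k$ to $y'$ starts with a half-edge of a standard subtree $U'\neq U_k$. Indeed, suppose that a geodesic starts with $U_k^\pm$. By the choice of $k$ it does not continue to $y_{k\pm1}$, so it continues to the centre of a polygon. These two edges lie in a square, and we replace them by the other two sides of that square.

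The intersection $U_k\cap U'$ has diameter at most $2$. So the set of points of $U_k$ within $\kappa'$ of $U'$ has bounded diameter, and contains boundedly many residues of $\sigma\cap U$. For the other residues we apply Lemma~\ref{gate} to $y_k$ and $y'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Fix $r$, and suppose that $d_Y(o,go)\leq r$ and $\|b(g)\|\leq r$. We bound the word length of $g$ in terms of $r$. We use words made of letters and \emph{syllables} $\Delta_e^j$ with $j\neq0$. The \emph{residue} of such a syllable is $hA_e$, where $h$ is the prefix before it.

\smallskip\noindent\textbf{Step 1.} \emph{There is a word for $g$ with at most $\ell=Mr+2M^3r^2$ letters whose syllables have distinct residues.}

By Lemma~\ref{words}, there is a word with at most $Mr$ letters. We may assume that its subwords without letters are reduced in the free group $D$. The syllables in each such subword then have distinct residues.

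Scan the word from the left. On meeting a syllable whose residue occurs again, consider the subword from that syllable to the last one with the same residue. It contains a letter, and represents some $h\in A_e$ with $d_Y(o,ho)\leq2Mr$. By Lemma~\ref{words}, we can replace it by a power of $\Delta_e$ followed by at most $2M^2r$ letters. Resume the scan after the replacement. There are at most $Mr$ replacements, which proves the claim.

Let $V$ be the set of residues of the syllables, and let $n(v)\neq0$ be the exponent at $v\in V$. The element $\xi=\sum_{v\in V}n(v)\beta_v$ satisfies $\|\xi\|\leq r+\ell$.

\smallskip\noindent\textbf{Step 2.} \emph{The cardinality of $V$ is bounded in terms of $r$.}

The letters cut the word into at most $\ell+1$ blocks. The $i$-th block traces an embedded path $\sigma_i$ in a tree $T_{y_i}$. For each pair with $y_i\neq y_j$, apply Lemma~\ref{two} to $y_i,y_j,\sigma_i$, obtaining a standard subtree $U_{ij}$. Discard the exceptional residues of these applications. For each $i$, discard also the residues of $\sigma_i$ lying in two distinct subtrees $U_{ij},U_{ij'}$. The number of discarded residues is bounded in terms of $\ell$.

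Let $v\in\sigma_i$ be a remaining residue. If it lies in some $U_{ij}$, choose a mirror through $v$ remote from $U_{ij}$. Otherwise choose any mirror transverse to $y_i$ at $v$. In both cases the mirror is transverse to $y_i$ at $v$. By Lemmas~\ref{meet}(a) and~\ref{two}, it contains no residue of any $T_{y_j}$ other than $v$. Its coefficient in $\xi$ is therefore $n(v)\neq0$. Distinct residues give distinct mirrors, so at most $r+\ell$ residues remain.

\smallskip\noindent\textbf{Step 3.} \emph{The exponents are bounded in terms of $r$.}

By Proposition~\ref{free}, some $v\in V$ satisfies $|n(v)|\leq\|\xi\|$. Then $\|\xi-n(v)\beta_v\|\leq(M+1)\|\xi\|$. Repeating the argument with $V-\{v\}$, we obtain $|n(w)|\leq(M+1)^{|V|}(r+\ell)$ for all $w\in V$.

\smallskip
Thus $g$ has bounded word length, and the action on the finite-dimensional $\cat(0)$ cube complex $Y\times Z$ is metrically proper.
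\end{proof}

\subsection{The extremal argument}\label{s52}
Let $X$ be the simplicial complex whose vertices are the residues, and whose simplices are the sets of residues with a common chamber. Since $A$ is the colimit of the groups $A_e$ and their intersections, $X$ is connected and simply connected \cite[Thm~2.4]{AH}.

A vertex $w$ in the link of $v$ determines the vertex or edge $v\cap w$ of $L_v$. A set of such vertices spans a simplex exactly when these cells lie in one closed edge. As $L_v$ has girth at least $8$, the link is flag and has no induced cycle of length $4,\ldots,7$. In particular $X$ is systolic.

We use two properties of systolic complexes \cite[\S\S1,\,7]{JS}. First, they are flag. Second, fix a vertex $x$ and let $S_n$ be the sphere of radius $n\geq1$ about it. For every simplex $\sigma$ with vertices in $S_n$, the vertices of $S_{n-1}$ adjacent to all of $\sigma$ form a non-empty simplex $\pi(\sigma)$.

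The next lemma is due to Osajda \cite{Os}. We include the short proof.

\begin{lem}\label{nested}
If $v,w\in S_n$ are adjacent, then one of $\pi(v),\pi(w)$ contains the other.
\end{lem}

\begin{proof}
Otherwise there are $v'\in\pi(v)-\pi(w)$ and $w'\in\pi(w)-\pi(v)$, and $n\geq2$. Choose $u\in\pi(vw)$, $q\in\pi(uv')$ and $q'\in\pi(uw')$. The vertices $q,q'$ are equal or adjacent, and neither is adjacent to $v$ or $w$. So the path $v'vww'$ closes up, within $\{w',q',q,v'\}$, to an induced cycle of length $4$, $5$ or $6$ in the link of $u$. This is a contradiction.
\end{proof}

For $v\in S_n$ set $\phi(v)=(n,-|\pi(v)|)$, and set $\phi(x)=(0,0)$. Order these pairs lexicographically. Lemma~\ref{nested} has the following consequence.
\begin{itemize}
\item[$(\dagger)$] If $w$ is adjacent to $v\neq x$ and $\phi(w)\leq\phi(v)$, then some chamber lies in $v$, in $w$, and in all the residues of $\pi(v)$.
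\end{itemize}

\begin{lem}\label{max}
On the residues of a reduced path in a mirror joining two residues, $\phi$ attains its maximum at an end.
\end{lem}

\begin{proof}
Suppose not. Then the path has consecutive residues $v_0,\ldots,v_{k+1}$, with $k\geq1$, such that $\phi$ is constant on $v_1,\ldots,v_k\in S_n$ and smaller at $v_0$ and $v_{k+1}$. By Lemma~\ref{nested}, the simplices $\pi(v_1),\ldots,\pi(v_k)$ are equal, say to $\pi$. Fix $u\in\pi$. We will find a forbidden closed path in $L_u$.

Let $\tau_i$ be the panel $v_i\cap v_{i+1}$. By $(\dagger)$, there is a chamber $g_i\in\tau_i$ lying in all the residues of $\pi$, for $0\leq i\leq k$. For $1\leq i\leq k$, the panels $\tau_{i-1},\tau_i$ are distinct and have the same reflection, so they are disjoint. Hence $g_{i-1}\neq g_i$, and $\mu_i=v_i\cap u$ is a panel containing both chambers. By (R2), the turn from $g_{i-1}$ to $g_i$ is even. We have $\mu_i\neq\mu_{i+1}$ for $i<k$, since otherwise $\mu_i=\tau_i$ would contain $g_{i-1}$. Thus $g_0,\ldots,g_k$ is a reduced path in $L_u$ with even turns at $\mu_1,\ldots,\mu_k$. It contains no loop, so it is embedded.

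We have $v_0\notin\pi$, because $g_1\notin\tau_0$. As $\phi(v_0)<\phi(v_1)$, it follows that $v_0\in S_n$, and that there is $u'\in\pi(v_0)-\pi$. Moreover $\pi\subset\pi(v_0)$ and $n\geq2$. Similarly there is $u''\in\pi(v_{k+1})-\pi$. Choose $q'\in\pi(uu')$ and $q''\in\pi(uu'')$. Then choose five chambers of $u$ lying respectively in
$$v_0\cap u',\qquad u'\cap q',\qquad q'\cap q'',\qquad q''\cap u'',\qquad u''\cap v_{k+1}.$$
List them after $g_0$ and before $g_k$. Consecutive chambers in this list share a residue other than $u$, so they are equal or adjacent edges of $L_u$.

None of the five chambers lies in a panel $\mu_i$, since $v_i$ is not adjacent to $u',u'',q'$ or $q''$. They therefore contain a path of length at most $5$ that joins the ends of $g_0,\ldots,g_k$ and uses none of these edges. We obtain a cyclically reduced closed path with a run of even turns and at most six other turns. This contradicts Lemma~\ref{closed}(a).
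\end{proof}

\begin{proof}[Proof of Proposition~\ref{free}]
We may assume $|V|\geq2$. Choose any $x$, and let $v\in V$ maximise $\phi$, so that $v\neq x$. Fix $u\in\pi(v)$. There is a panel $\mu$ of $v$ containing $v\cap u$.

Suppose that a mirror through $v$ contains another element of $V$. Let $w$ be the residue following $v$ on the path to that element. By Lemma~\ref{max}, we have $\phi(w)\leq\phi(v)$. By $(\dagger)$, the panel $v\cap w$ of the mirror meets $\mu$. It is thus equal or adjacent to $\mu$ in $L_v$. By (R2), this leaves only three possibilities for the mirror, while at least four mirrors pass through $v$.
\end{proof}

\section{The Burau representation}\label{s6}

The argument below combines the energy cocycle of a gauge group with a product formula, the latter in the spirit of \cite{GHW}. Recall that a countable group has the Haagerup property if and only if it has a proper conditionally negative definite function \cite{CCJJV}.

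\begin{proof}[Proof of Theorem~\ref{C}]
By \cite{Sq}, after a substitution $t=q^2$ and a conjugation, the image is a subgroup $G<\mathrm{GL}_3(\Z[q^{\pm1}])$ with the following property. For $|q|=1$, it preserves the Hermitian form given by the tridiagonal matrix $H(q)$ with diagonal entries $q+q^{-1}$ and adjacent entries $-1$. The eigenvalues of $H(q)$ are $q+q^{-1}$ and $q+q^{-1}\pm\sqrt2$.

Set $B(q)=|H(q)|^{1/2}$ and $u_g(q)=B(q)g(q)B(q)^{-1}$. For all but finitely many $q$, the map $g\mapsto u_g(q)$ takes values in a unitary conjugate of $\mathrm U(3)$ or $\mathrm U(2,1)$. The logarithm of the operator norm vanishes on $\mathrm U(3)$. On $\mathrm U(2,1)$ it is proportional to the displacement of the origin in the complex hyperbolic plane, which is conditionally negative definite \cite{FH}. The functions $\log\|B^{\pm1}\|$ are integrable on the circle. Hence $\psi_1(g)=\int\log\|u_g\|$ is finite and conditionally negative definite, and
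$$\int\log^+\|g(q)\|\leq\psi_1(g)+C$$
for a constant $C$.

Let $I$ be a closed arc about $q=1$ on which $H$ is positive definite. There $u_g$ is a smooth path in $\mathrm U(3)$. The map $g\mapsto u_g'u_g^{-1}$ is a cocycle for the adjoint action on $L^2(I,\mathfrak u(3))$. Its squared norm $\psi_2$ is conditionally negative definite.

Suppose that $\psi_1+\psi_2$ is bounded on an infinite subset of $G$. The corresponding paths $u_g$ are equicontinuous on $I$. So for each $\epsilon>0$ the subset contains $g\neq h$ with $\|g(q)-h(q)\|<\epsilon$ on $I$. A non-zero entry $f$ of $g-h$ then satisfies
$$\int\log|f|\leq C'+|I|\log\epsilon,$$
with $C'$ independent of $\epsilon$. But $f$ is a non-zero integral Laurent polynomial, so Jensen's formula gives $\int\log|f|\geq0$. This is a contradiction for small $\epsilon$. Hence $\psi_1+\psi_2$ is proper.
\end{proof}

\end{document}
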